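\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Minimal Hypersurfaces with Four Principal Curvatures]
{Chern conjecture on Minimal Hypersurfaces with Four Distinct Principal Curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed minimal hypersurface $M^n$ $(n\geqslant5)$ in $\mathbb{S}^{n+1}$ with constant scalar curvature and four distinct principal curvatures at every point is isoparametric. This establishes the stronger Chern conjecture for such hypersurfaces, with no Willmore or Dupin condition, no assumption on higher mean curvatures and no bound on the scalar curvature. If there are four distinct principal curvatures only on some open set, then $M^n$ is isoparametric or a hypersurface of revolution.
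\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a minimal hypersurface immersed in the unit sphere $\mathbb{S}^{n+1}$, with shape operator $h$. Write $S=|h|^2$ and $f_k=\tr h^k$. The scalar curvature equals $n(n-1)-S$. Following the work of Simons \cite{Sim}, Chern conjectured that in each dimension the constant values of $S$ attained by closed minimal hypersurfaces form a discrete set \cite{CDK,Yau}. All known examples with constant $S$ are isoparametric, that is, have constant principal curvatures, and the conjecture is now usually posed as a classification problem \cite{Ver}.

\vspace{2mm}
\noindent
\textbf{Chern conjecture (Stronger version).}
\textit{Every closed minimal hypersurface of $\mathbb{S}^{n+1}$ with constant scalar curvature is isoparametric.}
\vspace{2mm}

By M\"unzner \cite{Mun}, an isoparametric hypersurface has $g\in\{1,2,3,4,6\}$ distinct principal curvatures. If it is minimal, then $S=(g-1)n$ \cite{PT}. The conjecture holds for $n=3$ by Peng-Terng \cite{PT} and Chang \cite{Ch93}. For $n=4$, it was proved by Deng-Gu-Wei \cite{DGW} under the Willmore condition $f_3=0$, and by He-Xu-Zhao \cite{HXZ} when $f_3$ is constant. Tang-Wei-Yan \cite{TWY} and Tang-Yan \cite{TY} proved it in all dimensions when $f_1,\ldots,f_{n-1}$ are constant and the scalar curvature is nonnegative.

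Much of the work in general dimension concerns the gap above $S=n$. After \cite{PT,YC,SY}, the best unconditional estimate is that of Li-Xu-Xu-Zhao \cite{LXXZ}: if $S>n$, then $S>\frac85n$. For Willmore hypersurfaces, Ge-Tan-Yan-Zhang \cite{GTYZ1} obtained $S>2n-3$. The sharp bound $S\geqslant2n$ was then proved for constant $f_3$ in \cite{GTYZ2,Guan}. These results say nothing about $S>2n$.

Another approach leaves $S$ and $f_3$ unrestricted and fixes the number $g$ of distinct principal curvatures. For $g\leqslant2$ the conjecture is immediate. The next case was settled in 1994.

\vspace{2mm}
\noindent
\textbf{Chang theorem (\cite{Ch94}).}
\textit{A closed hypersurface of $\mathbb{S}^{n+1}$ with constant mean curvature, constant scalar curvature and three distinct principal curvatures at every point is isoparametric.}
\vspace{2mm}

Local versions were studied by Chen-Li \cite{CL} and, under conditions on higher mean curvatures, by Cheng-Chen-Li \cite{CCL}. The case $g=4$ is of particular interest, since it contains the infinite families of Ozeki-Takeuchi and Ferus-Karcher-M\"unzner (OT-FKM). Here Miyaoka \cite{Miy} obtained the following result. Recall that a hypersurface is Dupin if each principal curvature is constant along its own curvature surfaces.

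\vspace{2mm}
\noindent
\textbf{Miyaoka theorem (\cite{Miy}).}
\textit{A closed Dupin hypersurface of $\mathbb{S}^{n+1}$ with constant mean curvature, constant scalar curvature and four distinct principal curvatures at every point is isoparametric.}
\vspace{2mm}

We prove the stronger Chern conjecture for $g=4$ in every dimension $n\geqslant5$, without the Dupin condition.

\begin{thm}\label{main}
Let $M^n$ $(n\geqslant5)$ be a closed connected minimal hypersurface immersed in $\mathbb{S}^{n+1}$ with constant scalar curvature. If $M^n$ has exactly four distinct principal curvatures at every point, then $M^n$ is isoparametric. In particular, $n$ is even and $S=3n$.
\end{thm}

\begin{rem}
By the classification of isoparametric hypersurfaces \cite{CCJ,Chi}, $M^n$ is then of OT-FKM type or homogeneous with multiplicities $(2,2)$ or $(4,5)$. Together with \cite{Ch94,DGW}, Theorem \ref{main} also shows that every closed minimal Willmore hypersurface with constant scalar curvature and a constant number $g\leqslant4$ of distinct principal curvatures is isoparametric.
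\end{rem}

The proof does not use pinching estimates. A multiple principal curvature $\lambda$ has round spheres as curvature leaves, and it is classical that $(h-\lambda)^{-1}$ is an affine function on each leaf. The main step is to show that the constancy of $\tr h$ and $S$ forces this affine family to be isospectral. The structure equations then leave only the isoparametric hypersurfaces and two exceptional configurations, which we exclude by global arguments. Only one of these arguments needs the multiplicities to be constant on all of $M^n$, and this gives a second result.

\begin{thm}\label{open}
Let $M^n$ $(n\geqslant5)$ be a closed connected minimal hypersurface immersed in $\mathbb{S}^{n+1}$ with constant scalar curvature. Suppose that it has exactly four distinct principal curvatures on some nonempty open set. Then either $M^n$ is isoparametric, or its image is invariant under $SO(V)$ for a subspace $V\subset\mathbb{R}^{n+2}$ with $\dim V\geqslant3$, acting trivially on $V^\perp$.
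\end{thm}

\begin{rem}
If none of the four principal curvatures is simple, the conclusion is local: by Lemma \ref{const}, every piece of such a hypersurface is isoparametric. On the other hand, we do not treat $n=g=4$, and we do not exclude the second alternative of Theorem \ref{open} when the multiplicities vary. The general conjecture, including the unconditional second gap, remains open.
\end{rem}

\section{Preliminaries}

Let $x:M^n\to\mathbb{S}^{n+1}\subset\mathbb{R}^{n+2}$ be a connected minimal hypersurface with constant $S$. After passing to a double cover, we fix a unit normal $\nu$. Minimal hypersurfaces are real analytic, and we use this freely. With $D$ the Euclidean derivative,
\[
D_XY=\nabla_XY+\la hX,Y\ra\nu-\la X,Y\ra x,\qquad D_X\nu=-hX,
\]
and the Gauss equation is
\[
R(X,Y)Z=\la Y,Z\ra X-\la X,Z\ra Y+\la hY,Z\ra hX-\la hX,Z\ra hY .
\]
Put $T(X,Y)=(\nabla_Xh)Y$. By the Codazzi equation, $T(X,Y,Z)=\la T(X,Y),Z\ra$ is totally symmetric. We recall the standard identities
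\begin{equation}\label{simons}
\Delta x=-nx,\qquad \Delta\nu=-S\nu,\qquad \Delta h=(n-S)h,\qquad |T|^2=S(S-n).
\end{equation}

Let $U\subset M^n$ be a connected open set on which there are exactly four distinct principal curvatures $\lambda_1,\ldots,\lambda_4$, listed in any order. Their multiplicities $m_i$ are constant on $U$, and the $\lambda_i$ and their eigenbundles $E_i$ are analytic. We write $Z_k$ for the $E_k$-component of a vector $Z$. For sections $X$ of $E_i$ and $Y$ of $E_j$,
\begin{equation}\label{conn}
T(X,Y,Z)=(\lambda_i-\lambda_j)\la\nabla_ZX,Y\ra+Z(\lambda_i)\la X,Y\ra .
\end{equation}
For a unit vector $X\in E_i$ and any $Y$, the second variation formula for an eigenvalue is
\begin{equation}\label{hess}
\nabla^2\lambda_i(Y,Y)=\la(\nabla^2_{Y,Y}h)X,X\ra+2\sum_{k\ne i}\frac{|T(X,Y)_k|^2}{\lambda_i-\lambda_k}.
\end{equation}
If also $Y\in E_j$ is a unit vector, the Ricci identity gives
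\begin{equation}\label{ricci}
\la(\nabla^2_{Y,Y}h)X,X\ra-\la(\nabla^2_{X,X}h)Y,Y\ra=(\lambda_i-\lambda_j)(1+\lambda_i\lambda_j).
\end{equation}
If $T\equiv0$, then \eqref{ricci} would give $\lambda_i\lambda_j=-1$ for all $i\ne j$, which is impossible. Hence
\begin{equation}\label{Sn}
S>n .
\end{equation}

Suppose that $m_i\geqslant2$. Then $\lambda_i$ is constant along $E_i$, and $E_i$ is integrable (see \cite{CR}). Let $C_i$ be the inverse of $h-\lambda_i$ on $E_i^\perp$, and put
\[
\zeta_i=C_i\nabla\lambda_i,\qquad \eta_i=-x+\lambda_i\nu-\zeta_i .
\]
By \eqref{conn}, for sections $X,X'$ of $E_i$,
\begin{equation}\label{umb}
\nabla_{X'}X\equiv-\la X,X'\ra\zeta_i \pmod{E_i}.
\end{equation}
So each leaf of $E_i$ is an open piece of a round sphere with center $x_*=x+\eta_i/|\eta_i|^2$ and sectional curvature $|\eta_i|^2=1+\lambda_i^2+|\zeta_i|^2$. We parametrize it by
\[
\xi=|\eta_i|(x-x_*)\in\mathbb{S}^{m_i}\subset\mathbb{R}^{m_i+1}.
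\]

The next lemma comes from the classical description of $M^n$ as an envelope of its curvature spheres (cf. \cite{CR}). We drop the index $i$ and write $F=E^\perp$.

\begin{lem}\label{leaf}
Along a small piece of a leaf of $E$, there is an isometric trivialization of $F$, parallel for the connection induced by $\nabla$, in which the following hold.
\begin{enumerate}
\item $C=B_0+L_\xi$, where $B_0$ is constant and $L_\xi$ is linear in $\xi$.
\item $\zeta$ is constant, and $C(\nabla\tr C)^F-(\tr C)\,C\zeta$ is an affine function of $\xi$.
\item If $\lambda$ is constant on $U$, then $B_0=-\frac{\lambda}{1+\lambda^2}I$.
\end{enumerate}
\end{lem}

\begin{proof}
In the Lorentz space $\mathbb{R}^{n+2}\times\mathbb{R}$, consider the null vector $\hat x=(x,1)$ and the unit vector $K=(\nu+\lambda x,\lambda)$. The differential $dK$ vanishes on $E$, and for $Y\in F$,
\begin{equation}\label{iota}
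\iota(Y):=dK(CY)=-(Y,0)+\la\zeta,Y\ra\hat x .
\end{equation}
The map $\iota$ is isometric. Thus $K$ locally factors through a spacelike immersion of the leaf space $N$, and along a leaf $\iota$ identifies $F$ with one fixed tangent space of $N$. For $X\in E$ and sections $Y,Y'$ of $F$, differentiation of \eqref{iota} gives $\la\partial_X\iota(Y),\iota(Y')\ra=\la\nabla_XY,Y'\ra$. So this trivialization is parallel.

The vector $\hat x$ is normal to $N$, and $\la d\hat x(CY),\iota(Y')\ra=-\la CY,Y'\ra$. Hence $C$ is the shape operator of $N$ in the direction $\hat x$. The shape operator is linear in the normal vector, which proves (1), with $B_0$ the shape operator in the direction $(x_*,1)$.

The function $\lambda$ descends to $N$, and $\iota(\zeta)$ is its gradient there. If $\mathbf H$ is the trace of the second fundamental form of $N$, then $\tr C=\la\mathbf H,\hat x\ra$. Since $d\hat x(CY)=-\iota(CY)+\la\zeta,CY\ra\hat x$, we get
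\[
(CY)(\tr C)-(\tr C)\la C\zeta,Y\ra=\la d\mathbf H(\iota Y),\hat x\ra .
\]
For fixed $\iota Y$ the right side is affine in $\xi$. This proves (2).

If $\lambda$ is constant, then $(1+\lambda^2)(x_*,1)=\lambda K+(0,1)$. The shape operators in the directions $K$ and $(0,1)$ are $-I$ and $0$, which gives (3).
\end{proof}

We use (1) to extend $C$ to the whole sphere $\mathbb{S}^{m_i}$. A polynomial identity in $\xi$ that holds on a piece of a leaf holds on the whole sphere.

Finally, we call $E_i$ \emph{rotational} if $m_i\geqslant2$ and
\[
T(X,Y,Y')=0\qquad\text{for all }X\in E_i\text{ and }Y,Y'\in E_i^\perp .
\]
If this holds on an open subset of $U$, then it holds on $U$ by analyticity.

\section{Proof of Theorem \ref{main}}

We begin with several lemmas on the set $U$. In the first two, assume $m=m_4\geqslant2$ and write $\lambda,C,\zeta$ for $\lambda_4,C_4,\zeta_4$. The eigenvalues of $C$ are $c_j=1/\kappa_j$, where $\kappa_j=\lambda_j-\lambda$ for $j=1,2,3$. They satisfy
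\begin{equation}\label{conic}
\sum_{j=1}^3m_j\kappa_j=-n\lambda,\qquad \sum_{j=1}^3m_j\kappa_j^2=S+n\lambda^2,
\end{equation}
and the right sides are constant on each leaf of $E_4$.

\begin{lem}\label{circle}
Parametrize an arc of a circle in a leaf of $E_4$ by $z=e^{\sqrt{-1}\theta}$. If one of the $c_j$ is a rational function of $z$, then $c_1,c_2,c_3$ are constant on the arc.
\end{lem}

\begin{proof}
Let $c_1$ be rational. If it is constant, then so are $c_2$ and $c_3$ by \eqref{conic}. Suppose it is not.

The entries of $C$ are Laurent polynomials in $z$. So the $c_j$ extend to meromorphic functions on a compact connected Riemann surface $\mathcal R$ over the $z$-sphere, with poles only over $z=0$ and $z=\infty$. The nonconstant Laurent polynomial $c_1$ is real on $|z|=1$, so it has poles at both $0$ and $\infty$. Therefore every zero of $\kappa_2$ on $\mathcal R$ is a zero of $\kappa_1$.

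The equations \eqref{conic} define a nondegenerate conic, because the $\kappa_j$ are distinct. The nonconstant map $(\kappa_1,\kappa_2,\kappa_3)$ sends $\mathcal R$ onto its complex projective closure. The points of the conic with $\kappa_2=0$ are given by
\[
m_1\kappa_1^2+\frac{(n\lambda+m_1\kappa_1)^2}{m_3}=S+n\lambda^2 .
\]
Both roots of this quadratic vanish only if $\lambda=0$ and $S=0$. So there is a point with $\kappa_2=0$ and $\kappa_1\ne0$, a contradiction.
\end{proof}

\begin{lem}\label{const}
If $m_i\geqslant2$, then all four principal curvatures are constant along $E_i$.
\end{lem}

\begin{proof}
Take $i=4$. Suppose first that $m_1,m_2,m_3$ are not all equal. Then one of them differs from both of the others. On a circle in a leaf, the corresponding $c_j$ is the only root of its multiplicity of the characteristic polynomial of $C$, whose coefficients lie in $\mathbb{C}(z)$. Hence $c_j\in\mathbb{C}(z)$, and Lemma \ref{circle} applies.

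Now let $m_1=m_2=m_3=\mu$. Denote by $\sigma_k$ and $\varepsilon_k$ the elementary symmetric functions of the $c_j$ and of the $\kappa_j$, respectively. By Newton's formulas, the $\sigma_k$ are polynomials in $\xi$, and $\sigma_1=\mu^{-1}\tr C$ is affine. By \eqref{conic},
\[
\varepsilon_1=-\frac{n\lambda}{\mu},\qquad 2\varepsilon_2=\varepsilon_1^2-\frac{S+n\lambda^2}{\mu}
\]
are constant on each leaf. Moreover $\sigma_1=\varepsilon_2\sigma_3$ and $\sigma_2=\varepsilon_1\sigma_3$. Where $\varepsilon_2\ne0$, we put $s=\varepsilon_1/\varepsilon_2$ and obtain
\begin{equation}\label{sigma}
\sigma_2=s\sigma_1,\qquad \sigma_3=\sigma_1/\varepsilon_2 .
\end{equation}
There it suffices to show that $\sigma_1$ is constant on the leaf.

\vspace{2mm}
\noindent\emph{Case 1: $\lambda$ is constant on $U$.}
By Lemma \ref{leaf}, $C=bI+L_\xi$ with $b=-\lambda/(1+\lambda^2)$. With $\tau=\mu^{-1}\tr L_\xi$, we have
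\[
\sigma_1=3b+\tau,\qquad \sigma_2=3b^2+2b\tau+\tfrac12\big(\tau^2-\mu^{-1}\tr L_\xi^2\big).
\]
If $\varepsilon_2=0$, then $\sigma_1\equiv0$. This gives $b=\lambda=0$ and then $2\varepsilon_2=-S/\mu\ne0$. So $\varepsilon_2\ne0$.

Suppose $\tau\not\equiv0$. The odd and even parts of $\sigma_2=s\sigma_1$ give $s=2b$ and
\[
\tau^2-\mu^{-1}\tr L_\xi^2=6b^2 .
\]
Hence $b=0$, and $L_\xi=0$ whenever $\tau(\xi)=0$. Then $C$ is $\tau(\xi)$ times a fixed matrix, which contradicts the constancy of $\tr C^{-2}$. Thus $\sigma_1$ is constant.

\vspace{2mm}
In the remaining cases $\lambda$ is not constant. By analyticity, it is enough to work on the dense open set where $\varepsilon_2\ne0$ and $\zeta\ne0$. Suppose that $\sigma_1$ is not constant on a piece of a leaf there. Choose coordinates so that $\sigma_1$ is an affine function of $\xi_1$ alone. By \eqref{sigma}, so are $\sigma_2$ and $\sigma_3$.

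\vspace{2mm}
\noindent\emph{Case 2: $\lambda$ is not constant and $\mu=1$.}
Restrict to a great $2$-sphere that contains the $\xi_1$-axis and meets this piece. On it,
\[
C=B+r\big(Pe^{\sqrt{-1}\theta}+\bar Pe^{-\sqrt{-1}\theta}\big),\qquad B=B_0+\xi_1L_1,\quad r^2=1-\xi_1^2,
\]
where $P$ is a constant complex symmetric $3\times3$ matrix.

If $P=0$, the leading coefficients of $\sigma_2$ and $\sigma_3$ in $\xi_1$ show that $L_1$ has rank one. Then $\partial_{\xi_1}\tr C^{-1}=-\tr(C^{-1}L_1C^{-1})\ne0$, contrary to \eqref{conic}. So $P\ne0$.

The traces of $C$, $C^2$ and $C^3$ do not depend on $\theta$. Their Fourier coefficients show that $P$ is nilpotent and that
\begin{equation}\label{fourier}
\tr BP=0,\qquad \tr BP^2=0,\qquad \tr B^2P+r^2\tr P^2\bar P=0 .
\end{equation}
Take $0\ne w\in\ker P\cap\operatorname{im}P$. Then $w^tw=0$. Let $e$ be a real unit vector with $e^tw=0$. Since $Pw=0$ and $\tr P=0$,
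\[
P=\beta(ew^t+we^t)+\gamma ww^t,\qquad P^2=\beta^2ww^t
\]
for some $\beta,\gamma\in\mathbb{C}$.

If $\beta\ne0$, the first two equations of \eqref{fourier} give $w^tBw=e^tBw=0$. So $Bw=bw$, where $b$ is real and affine in $\xi_1$. The third equation becomes $\beta^2\bar\gamma|w|^4=0$, so $\gamma=0$. The quadratic form of $C-bI$ then vanishes on the plane $e^\perp$, and therefore $b$ is an eigenvalue of $C$.

If $\beta=0$, then \eqref{fourier} gives $w^tBw=w^tB^2w=0$, so again $Bw\in\mathbb{C}w$. Now $e$ is an eigenvector of $B$ and $Pe=0$. Thus $e^tBe$ is an eigenvalue of $C$.

In either case $C$ has an eigenvalue that is affine in $\xi$. By Lemma \ref{circle}, $\sigma_1$ is constant, a contradiction.

\vspace{2mm}
\noindent\emph{Case 3: $\lambda$ is not constant and $\mu\geqslant2$.}
If $m\ne\mu$, the first paragraph of the proof applies to $E_1,E_2,E_3$ and shows that $\lambda$ is constant. So $m=\mu$, and
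\[
\varepsilon_1=-4\lambda,\qquad \varepsilon_2=6\lambda^2-\frac{S}{2\mu}.
\]
For $Y\in E_j$ with $j\leqslant3$ we have $Y(\lambda_j)=0$, that is, $Y(\kappa_j)=-Y(\lambda)$. Differentiating $\kappa_j^3-\varepsilon_1\kappa_j^2+\varepsilon_2\kappa_j-\varepsilon_3=0$ along $Y$ gives
\[
Y(\varepsilon_3)=(\kappa_j^2-\varepsilon_1\kappa_j-\varepsilon_2)\,Y(\lambda)=(\varepsilon_3c_j-2\varepsilon_2)\,Y(\lambda).
\]
Since $\sigma_1=\varepsilon_2/\varepsilon_3$ and $Y(\varepsilon_2)=-3\varepsilon_1Y(\lambda)$, it follows that
\[
C(\nabla\sigma_1)^F=\sigma_1(2\sigma_1-3s-C)\zeta .
\]
By Lemma \ref{leaf}(2), $\sigma_1(C-\sigma_1)\zeta$ is affine in $\xi$. Both $\sigma_1$ and $(C-\sigma_1)\zeta$ are affine, and $|\xi|^2$ is not divisible by $\xi_1$. Hence $(C-\sigma_1)\zeta$ is constant. So for the constant unit vector $u=\zeta/|\zeta|$,
\[
Cu=\sigma_1u+v
\]
with $v$ constant.

Apply $C^3-\sigma_1C^2+\sigma_2C-\sigma_3=0$ to $u$ and take the inner product with $u$. Using \eqref{sigma}, we obtain
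\[
\big(\la u,v\ra+s\big)\sigma_1^2+\big(|v|^2+s\la u,v\ra-\varepsilon_2^{-1}\big)\sigma_1+\la Cv,v\ra=0 .
\]
The last two terms are affine in $\xi$, while $\sigma_1^2$ is not. So $\la u,v\ra=-s$, and
\[
|Cu|^2=\sigma_1^2-2\sigma_2+|v|^2\geqslant c_1^2+c_2^2+c_3^2 .
\]
This is impossible, since $|Cu|^2\leqslant\max_jc_j^2$ and no $c_j$ is zero.
\end{proof}

Lemma \ref{const} gives algebraic conditions on $T$. Let $m_i\geqslant2$. For $X\in E_i$, let $T_X$ be the symmetric endomorphism of $E_i^\perp$ defined by $T(X,\cdot,\cdot)$. By \eqref{conn} and Lemma \ref{const}, its diagonal blocks $E_j\to E_j$ vanish. For unit vectors $X\in E_i$ and $Y\in E_j$, $j\ne i$, set
\[
Q(X,Y)=\sum_{k\ne i,j}\frac{|T(X,Y)_k|^2}{(\lambda_k-\lambda_i)(\lambda_k-\lambda_j)} .
\]

\begin{lem}\label{alg}
Let $m_i\geqslant2$.
\begin{enumerate}
\item $Q(X,Y)$ does not depend on $X$. If also $m_j\geqslant2$, then
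\[
2Q(X,Y)=1+\lambda_i\lambda_j+\la\zeta_i,\zeta_j\ra .
\]
\item $\tr(C_iT_XC_i)^2=c\,|X|^2$, where $c$ is constant along each leaf of $E_i$. The cubic form $\tr(C_iT_XC_i)^3$ on $E_i$ is divisible by $|X|^2$.
\item If $m_j\geqslant2$ and $j\ne i$, then for $X\in E_i$, $Y\in E_j$ and every $l$,
\[
\sum_{k\ne i,j}\frac{\la T(X,Y)_k,\nabla\lambda_l\ra}{(\lambda_k-\lambda_i)(\lambda_k-\lambda_j)}=0 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{const} and \eqref{umb}, $\nabla^2\lambda_j(X,X)=\la\zeta_i,\nabla\lambda_j\ra$. Also $T(X,Y)_j=0$ and $T(X,Y)_i=Y(\lambda_i)X$. Thus \eqref{hess} and \eqref{ricci} give
\[
2Q(X,Y)=1+\lambda_i\lambda_j+\frac{\la\zeta_i,\nabla\lambda_j\ra-\nabla^2\lambda_i(Y,Y)}{\lambda_i-\lambda_j}+\frac{2\,Y(\lambda_i)^2}{(\lambda_i-\lambda_j)^2},
\]
which does not involve $X$. If $m_j\geqslant2$, then $Y(\lambda_i)=0$ and $\nabla^2\lambda_i(Y,Y)=\la\zeta_j,\nabla\lambda_i\ra$. Substituting $\nabla\lambda_i=(h-\lambda_i)\zeta_i$ and $\nabla\lambda_j=(h-\lambda_j)\zeta_j$ proves (1).

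The traces of $C_i^2$ and $C_i^3$ are constant on the sphere of Lemma \ref{leaf}. The even part of the first and the odd part of the second show that, on $\mathbb{R}^{m_i+1}$, the form $\tr L_\xi^2$ is a multiple of $|\xi|^2$ and
\[
\tr L_\xi^3=-3|\xi|^2\tr(B_0^2L_\xi).
\]
Differentiating $C_i$ along $X$ gives $|\eta_i|L_X=-C_iT_XC_i$. This proves (2).

Finally, (3) is the identity $[X,Y](\lambda_l)=0$, written out by means of \eqref{conn}.
\end{proof}

We now divide the argument according to the number of simple principal curvatures. We repeatedly use two facts about a Euclidean space of dimension at least two: the real polynomial $|X|^2$ is irreducible, and a linear form whose square is constant on the unit sphere is zero.

\begin{lem}\label{twothree}
Suppose that exactly two or three of the $m_i$ equal $1$, and that the principal curvatures are not all constant on $U$. Then some $E_i$ is rotational.
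\end{lem}

\begin{proof}
When $m_k=1$, let $e_k$ be a local unit section of $E_k$.

First let $m_1=m_2=m_3=1$. For $X\in E_4$, Lemma \ref{alg}(2) says that
\[
T(X,e_1,e_2)\,T(X,e_1,e_3)\,T(X,e_2,e_3)
\]
is divisible by $|X|^2$. So at each point one of these three linear forms vanishes, say the first. By Lemma \ref{alg}(1) with $Y=e_1$ and $Y=e_2$, the other two vanish as well. Hence $E_4$ is rotational.

Now let $m_1=m_2=1$ and $m_3,m_4\geqslant2$. If $T(E_3,E_4)\equiv0$, then Lemma \ref{alg}(1) with $Y=e_1$ gives $T(E_3,e_1,e_2)=0$, and $E_3$ is rotational. Otherwise, by analyticity, there is an open set on which $T(E_3,E_4)\ne0$ and some $\nabla\lambda_l\ne0$. We derive a contradiction on this set.

The vectors $T(X,Y)$, for $X\in E_3$ and $Y\in E_4$, and all the gradients $\nabla\lambda_l$ lie in the plane $E_1\oplus E_2$. By Lemma \ref{alg}(3), the vectors $T(X,Y)$ lie on a line. So we may write
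\[
T(X,Y)=\la\Phi X,Y\ra\,t,\qquad t=t_1e_1+t_2e_2\ne0,\qquad 0\ne\Phi:E_3\to E_4 .
\]
Put $p=C_4t$ and $q=C_3t$, so that $Q(X,Y)=\la\Phi X,Y\ra^2\la p,q\ra$. The number $\la\Phi X,Y\ra$ takes both zero and nonzero values on unit vectors. Hence Lemma \ref{alg}(1) gives
\begin{equation}\label{pq}
\la p,q\ra=0,\qquad 1+\lambda_3\lambda_4+\la\zeta_3,\zeta_4\ra=0 .
\end{equation}
In particular $t_1t_2\ne0$, and $t_1^2/t_2^2$ is a function of the principal curvatures.

Both $t$ and the gradients $\nabla\lambda_l$ are orthogonal to $C_3C_4t$, by \eqref{pq} and Lemma \ref{alg}(3). Therefore $\nabla\lambda_l=a_lt$ for some functions $a_l$. Thus $\zeta_3=a_3q$ and $\zeta_4=a_4p$ are orthogonal, and \eqref{pq} yields
\begin{equation}\label{l34}
\lambda_3\lambda_4=-1,\qquad a_4=a_3/\lambda_3^2 .
\end{equation}

Let $\ell(X)=T(X,e_1,e_2)$ for $X\in E_3$. By Lemma \ref{alg}(1) with $Y=e_1$, a combination of $\ell(X)^2$ and $|\Phi X|^2$ with nonzero coefficients is a multiple of $|X|^2$. By Lemma \ref{alg}(2), $\ell(X)|\Phi X|^2$ is divisible by $|X|^2$. Together these give $\ell=0$ and show that $|\Phi X|^2$ is a multiple of $|X|^2$. The same holds with $E_3$ and $E_4$ exchanged. So $m_3=m_4$, and we may normalize $\Phi$ to be an isometry. Then $t_1$ and $t_2$ are constant along the leaves of $E_3$ and $E_4$, by the first statement of Lemma \ref{alg}(2) and the constancy of $t_1^2/t_2^2$.

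Use the trivialization of Lemma \ref{leaf} along a leaf of $E_3$. By \eqref{conn},
\[
\partial_Xe_k=\la p,e_k\ra\,\Phi X\qquad(k=1,2).
\]
Thus $q$ is a constant vector, and $\partial_X(p/|p|)=|p|\,\Phi X$. So $p/|p|$ maps the leaf by a homothety of ratio $|p|$ into the unit sphere of $q^\perp$. This sphere has dimension $m_4=m_3\geqslant2$. Comparing sectional curvatures gives $|\eta_3|^2=|p|^2$. Likewise $|\eta_4|^2=|q|^2$. By \eqref{l34}, these two equations read
\[
1+\lambda_3^2+a_3^2|q|^2=|p|^2,\qquad
1+\lambda_3^2+a_3^2\lambda_3^{-2}|p|^2=\lambda_3^2|q|^2 .
\]
Subtracting, we find $\big(|p|^2-\lambda_3^2|q|^2\big)\big(1+a_3^2\lambda_3^{-2}\big)=0$. Hence $|p|^2=\lambda_3^2|q|^2$.

Set $r_k=(\lambda_k-\lambda_3)/(\lambda_k-\lambda_4)$, so that $\la p,e_k\ra=r_k\la q,e_k\ra$. From $\la p,q\ra=0$ we get $|p|^2=-r_1r_2|q|^2$. Therefore $r_1r_2+\lambda_3^2=0$, and by \eqref{l34} this means
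\[
0=(\lambda_1-\lambda_3)(\lambda_2-\lambda_3)+(\lambda_1\lambda_3+1)(\lambda_2\lambda_3+1)=(1+\lambda_1\lambda_2)(1+\lambda_3^2).
\]
So $\lambda_1\lambda_2=\lambda_3\lambda_4=-1$. With $A=\lambda_1+\lambda_2$ and $A'=\lambda_3+\lambda_4$, we now have
\[
A+m_3A'=0,\qquad A^2+m_3A'^2=S-n .
\]
Hence $A$ and $A'$ are locally constant, and so are all the $\lambda_l$. This contradicts the choice of the open set.
\end{proof}

\begin{lem}\label{one}
Suppose that $M^n$ is closed, that exactly one of the $m_i$ equals $1$, and that the principal curvatures are not all constant on $U$. Then some $E_i$ is rotational.
\end{lem}

\begin{proof}
Let $m_1=1$, let $e$ be a local unit section of $E_1$, and denote derivatives along $e$ by a prime. Below, $i$ and $j$ range over $\{2,3,4\}$.

All gradients $\nabla\lambda_l$ are parallel to $e$, and on a dense set one of them is nonzero. So Lemma \ref{alg}(3) gives $T(E_i,E_j,e)=0$ for $i\ne j$. If also $T(E_2,E_3,E_4)\equiv0$, then $E_2$ is rotational. Suppose instead that $T(E_2,E_3,E_4)\ne0$ on some open set, and work there.

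By \eqref{conn},
\[
\nabla_ee=0,\qquad \nabla_Xe=-y_jX\quad(X\in E_j),\qquad y_j=\frac{\lambda_j'}{\lambda_j-\lambda_1}.
\]
Since $[X,e]\perp e$ for $X\perp e$, the $y_j$ are constant along $e^\perp$. The Gauss equation for $\la R(X,e)e,X\ra$ gives
\begin{equation}\label{riccati}
y_j'=y_j^2+1+\lambda_1\lambda_j .
\end{equation}
For $X\in E_2$, $Y\in E_3$ and $Z\in E_4$, it gives
\[
0=\la R(X,Y)e,Z\ra=T(X,Y,Z)\left(\frac{y_2-y_4}{\lambda_2-\lambda_4}-\frac{y_3-y_4}{\lambda_3-\lambda_4}\right).
\]
Hence $y_j=\alpha+\beta\lambda_j$ for functions $\alpha,\beta$ that are constant along $e^\perp$. Substituting this in \eqref{riccati}, we obtain
\[
\alpha'=1+\alpha^2+\alpha\beta\lambda_1,\qquad \beta'=\alpha\beta+\lambda_1(1+\beta^2).
\]
Consequently the vector $v=e+\alpha x-\beta\nu$ satisfies
\[
D_Xv=0\quad(X\perp e),\qquad D_ev=(\alpha+\beta\lambda_1)v .
\]
So $a=v/|v|$ is locally a constant vector of $\mathbb{R}^{n+2}$.

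Define $\phi=\la x,a\ra$ and $\psi=\la\nu,a\ra$ on all of $M^n$. Note that $\nabla\phi=e/|v|\ne0$ on the open set. There, differentiating $\tr h$ and $S$ along $e$ gives
\[
\sum_jm_j(\lambda_j-\lambda_1)^2(\alpha+\beta\lambda_j)=0 .
\]
This can be written as
\[
\tr\big(W^2(\phi I-\psi h)\big)=0,\qquad W=|\nabla\phi|^2h-\la h\nabla\phi,\nabla\phi\ra I .
\]
By analyticity, the last identity holds on all of $M^n$. Since $h$ is trace-free and nonzero, $W\ne0$ on the dense set where $\nabla\phi\ne0$. It follows that
\[
|\phi|\leqslant\sqrt S\,|\psi|\qquad\text{on }M^n .
\]

Let $\Omega$ be a component of $\{\phi\ne0\}$. Then $\psi$ has no zero in $\Omega$, and $\Delta\psi=-S\psi$ by \eqref{simons}. For a Lipschitz function $u$ with compact support in $\Omega$, integration by parts gives
\[
\int_\Omega|\nabla u|^2-S\int_\Omega u^2=\int_\Omega\psi^2\,|\nabla(u/\psi)|^2\geqslant0 .
\]
Take $u=\max\{|\phi|-\delta,0\}$ on $\Omega$. Since $\Delta\phi=-n\phi$, we have $\int_\Omega|\nabla u|^2=n\int_\Omega u|\phi|$. Letting $\delta\to0$ gives $n\geqslant S$, which contradicts \eqref{Sn}.
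\end{proof}

\begin{lem}\label{rot}
Let $E=E_i$ be rotational, and drop the index $i$. Then for $Y\in F=E^\perp$,
\begin{equation}\label{rotform}
\nabla_Y\zeta=-Y-\lambda hY-\la\zeta,Y\ra\zeta,\qquad D_Y\eta=-\la\zeta,Y\ra\eta .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{conn}, $\nabla_Y$ preserves $E$ and $F$. Let $X$ be a unit section of $E$. By \eqref{umb}, the $F$-components of $\nabla_Y\nabla_XX$, $\nabla_X\nabla_YX$ and $\nabla_{[Y,X]}X$ are $-\nabla_Y\zeta$, $0$ and $\la\zeta,Y\ra\zeta$, respectively. The first formula now follows from $R(Y,X)X=Y+\lambda hY$. The second follows by differentiating $\eta=-x+\lambda\nu-\zeta$ and using $Y(\lambda)=\la(h-\lambda)\zeta,Y\ra$.
\end{proof}

With these lemmas in hand, we can prove the main theorem.

\vspace{2mm}
\noindent
\textbf{\textit{Proof of Theorem \ref{main}.}}
We may take $U=M^n$. Suppose that the principal curvatures are not all constant. By Lemma \ref{const}, at least one of them is simple. Since $n\geqslant5$, at most three are simple. By Lemmas \ref{twothree} and \ref{one}, some $E=E_i$ is rotational. Write $\lambda=\lambda_i$.

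Consider the function $\rho=|\eta|^2$ on $M^n$. By \eqref{rotform}, $Y(\rho)=-2\rho\la\zeta,Y\ra$ for $Y\in F$. At a maximum point of $\rho$ we therefore have $\zeta=0$, and for unit $Y\in E_j$, $j\ne i$,
\[
0\geqslant\nabla^2\rho(Y,Y)=-2\rho\la\nabla_Y\zeta,Y\ra=2\rho(1+\lambda\lambda_j).
\]
After reversing $\nu$ if necessary, we get $\lambda<0<\lambda_j$ at this point for all $j\ne i$. The four principal curvatures never meet, so $\lambda$ is the smallest one everywhere. As $\tr h=0$, it follows that $\lambda<0$ on $M^n$.

At a maximum point of $\lambda$ we have $\nabla\lambda=0$. Since $E$ is rotational, \eqref{conn} shows that $T(X,\cdot)=0$ there for every $X\in E$. Summing \eqref{hess} over an orthonormal basis and using \eqref{simons} and \eqref{Sn}, we obtain
\[
0\geqslant\Delta\lambda=(n-S)\lambda>0 .
\]
This contradiction shows that $M^n$ is isoparametric. By \cite{Mun}, its multiplicities are equal in pairs, so $n$ is even. By \cite{PT}, $S=3n$.
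\hfill$\Box$

\section{Proof of Theorem \ref{open}}

\begin{proof}
Let $U$ be a connected open set with exactly four distinct principal curvatures. If they are constant on $U$, then all the $f_k$ are constant on $M^n$ by analyticity, and $M^n$ is isoparametric. Otherwise, Lemmas \ref{const}, \ref{twothree} and \ref{one} give a rotational eigenbundle $E=E_i$ on $U$.

Consider the subspace $V=E\oplus\mathbb{R}\eta$ of $\mathbb{R}^{n+2}$, of dimension $m_i+1\geqslant3$. It is constant along each leaf of $E$, being parallel to the affine span of the leaf. For $Y\in F$ and a section $X$ of $E$, we have $D_YX=\nabla_YX\in E$, and $D_Y\eta\in\mathbb{R}\eta$ by Lemma \ref{rot}. Hence $V$ is constant on $U$.

Since $x\perp E$ and $\la x,\eta\ra=-1$, the orthogonal projection of $x$ to $V$ is $-\eta/|\eta|^2$. So for every $\mathcal A\in\mathfrak{so}(V)$, the vector $\mathcal Ax$ lies in $E$ and is tangent to $M^n$ on $U$. By analyticity, $\la\mathcal Ax,\nu\ra=0$ on all of $M^n$. Thus $\mathcal Ax$ defines a vector field on the closed manifold $M^n$, whose flow covers the rotations generated by $\mathcal A$. The image of $M^n$ is therefore invariant under $SO(V)$.
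\end{proof}

\end{document}
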